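# Hausdorff measure laws for $S$-arithmetic inhomogeneous approximation on manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inhomogeneous dual approximation on products of analytic nondegenerate manifolds in $\mathbb Q_\nu^n$, $\nu\in S$. We prove a divergence theorem for Hausdorff $s$-measures for every finite $S$, removing the loss at the infinite place in the work of Datta and Ghosh. We prove the matching convergence theorem when $s$ is within $1/2$ of the dimension of the manifold. The zero–full law holds for all $s$ and all manifolds exactly when $|S|=1$ or $n\le2$. The dimension formula it predicts always holds exactly when $|S|=1$ or $n\le3$. In the other cases we obtain an upper bound with $\lfloor (n+1)^2/4\rfloor$ in place of $n+1$, and Veronese curves attain it for large exponents.

## 1. Introduction

Let $S$ be a set of $l$ places of $\mathbb Q$, which may or may not contain $\infty$. For $\nu\in S$, let $\mathbf U_\nu\subset\mathbb Q_\nu^{m_\nu}$ be open, and let $\mathbf f_\nu:\mathbf U_\nu\to\mathbb Q_\nu^n$ and $\Theta_\nu:\mathbf U_\nu\to\mathbb Q_\nu$ be maps. Put $\mathbf U=\prod\mathbf U_\nu$ and $m=\sum m_\nu$. We use the supremum metric and write $|\cdot|$ for Haar measure. For $\mathbf a=(a_0,\dots,a_n)\in\mathbb Z^{n+1}$ put
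$$H(\mathbf a)=\max|a_i|,\qquad L_{\mathbf a,\nu}=a_0+\sum_{i=1}^na_if_\nu^{(i)},\qquad F_{\mathbf a,\nu}=L_{\mathbf a,\nu}+\Theta_\nu .$$
Let $\psi_\nu:[1,\infty)\to(0,1]$ be non-increasing functions tending to $0$. We study the set $\mathcal W$ of $\mathbf x\in\mathbf U$ such that
$$|F_{\mathbf a,\nu}(x_\nu)|_\nu<\psi_\nu(H(\mathbf a))\qquad(\nu\in S)\tag{1.1}$$
for infinitely many $\mathbf a$ with $(a_1,\dots,a_n)\ne0$. This paper contains:

1. a divergence theorem for $\mathcal H^s(\mathcal W)$, valid for all $S$ and all $s>m-l$;
2. the matching convergence theorem for $s>m-\frac12$, and for all $s>m-l$ if $l=1$ or $n\le2$;
3. a general upper bound for $\dim\mathcal W$, with examples showing that it is attained and that the convergence theorem cannot hold in general.

### 1.1. Diophantine approximation on manifolds

Over $\mathbb R$, the extremality theorem of Kleinbock and Margulis [KM] was followed by the Khintchine–Groshev theorem for nondegenerate manifolds [BKM, BBKM]. The Hausdorff theory began with Baker and Schmidt [BS] and Bernik [Be], who determined the dimension for the Veronese curve. The divergence case for Hausdorff measures was proved in [BDV], and inhomogeneously in [BaBeVe]. The convergence case is part of the generalised Baker–Schmidt problem. Results on it include [Hu] for planar curves, [HSS] for curved hypersurfaces, and [BBD] for the dimension on curves near the critical exponent.

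In the $S$-arithmetic setting, extremality is due to Kleinbock and Tomanov [KT]. For Haar measure, Mohammadi and Salehi Golsefidy proved the convergence theorem, and the divergence theorem for one prime [MS1, MS2]. See [BDB] for polynomials, and [Lu] for a dimension result on approximation by algebraic numbers at several places.

The closest work is that of Datta and Ghosh [DG], in which $\psi_\nu=\psi^{1/l}$ for all $\nu$. They proved the Hausdorff divergence theorem when $\infty\notin S$. When $\infty\in S$, they proved it for a larger set, obtained by weakening the real inequality in (1.1) by a factor $H(\mathbf a)$. Their convergence theorem concerns Haar measure. Hussain, Schleischitz and Ward [HSW] later obtained Hausdorff convergence results for one prime under a Hessian condition.

### 1.2. Main results

We make the following assumptions.

* **(I1)** The maps $\mathbf f_\nu$ and $\Theta_\nu$ are analytic.
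* **(I2)** The functions $1,f_\nu^{(1)},\dots,f_\nu^{(n)}$ are linearly independent on every nonempty open subset of $\mathbf U_\nu$.
* **(I3)** For finite $p\in S$, we have $\|\mathbf f_p\|_p\le1$ and $|\Theta_p|_p\le1$.

For upper bounds we need one more.

* **(I4)** For finite $p\in S$, there is no nonempty open set on which $\Theta_p=b_0+\mathbf b\cdot\mathbf f_p$ with $\mathbf b\neq0$.

Constant shifts satisfy (I4). Throughout, $m-l<s\le m$ and
$$\sigma=s-m+l\in(0,l],\qquad\bar\sigma=\lceil\sigma\rceil .$$
For a positive vector $\rho=(\rho_\nu)$ with decreasing rearrangement $\rho_1\ge\dots\ge\rho_l$, consider Falconer's singular value function
$$\Phi_\sigma(\rho)=\rho_1\cdots\rho_{\bar\sigma-1}\,\rho_{\bar\sigma}^{\,\sigma-\bar\sigma+1}=\max\Big\{\prod\rho_\nu^{w_\nu}:0\le w_\nu\le1,\ \sum w_\nu=\sigma\Big\}.$$
For every $h>0$,
$$h^{\sigma-l}\prod\max(\rho_\nu,h)\ge\Phi_\sigma(\rho),\quad\text{with equality if }h=\rho_{\bar\sigma}.\tag{1.2}$$
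Put $r_p(Q)=\psi_p(Q)$ and $r_\infty(Q)=\psi_\infty(Q)/Q$. The relevant series is
$$\sum_{Q=1}^\infty Q^n\,\Phi_\sigma(r(Q)).\tag{1.3}$$

**Theorem 1.1.** *Assume (I1)–(I3). If (1.3) diverges, then $\mathcal H^s(\mathcal W\cap B)=\mathcal H^s(B)$ for every ball $B\subset\mathbf U$.*

**Theorem 1.2.** *Assume (I1)–(I4) and one of*
$$\text{(i) } s>m-\tfrac12,\qquad\text{(ii) } l=1,\qquad\text{(iii) } n\le2 .$$
*If (1.3) converges, then $\mathcal H^s(\mathcal W)=0$.*

Set $M=\max\{n+1,\lfloor(n+1)^2/4\rfloor\}$. Thus $M=n+1$ exactly when $n\le3$.

**Theorem 1.3.** *Assume (I1)–(I4). If $\Phi_\sigma(r(Q))\ll Q^{-M}$, then $\dim\mathcal W\le s$.*

**Theorem 1.4.** *Let $l\ge2$ and $n\ge3$. Take $\mathbf U_p=\mathbb Z_p$, $\mathbf U_\infty=(0,1)$, $\mathbf f_\nu(x)=(x,\dots,x^n)$, $\Theta_\nu=0$ and $\psi_\nu=\psi$ for all $\nu$.*

*(a) Let $\psi(Q)^s=Q^{-n-1}(1+\log Q)^{-2}$. Suppose that $s\le\lfloor l/2\rfloor$, or that $s<l-1$ and $n$ is large in terms of $s$ and $l$. Then (1.3) converges, but $\mathcal H^s(\mathcal W)=\infty$.*

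*(b) If $\psi(Q)=Q^{-\tau}$ with $\tau\ge M/\lfloor l/2\rfloor$, then $\dim\mathcal W=M/\tau$.*

### 1.3. Remarks

1. Let $\psi_\nu=\psi^{1/l}$. If $\infty\notin S$, then (1.3) is the series of [DG]. If $\infty\in S$, it is $\sum Q^{n-\max(0,\sigma-l+1)}\psi(Q)^{\sigma/l}$, whereas [DG] require $\sum Q^{n-1}\psi(Q)^{\sigma/l}=\infty$. So Theorem 1.1 reaches the smaller set $\mathcal W$, and for $s<m$ it does so under a weaker hypothesis. Omitting $a_0$ from the height when $\infty\in S$, as in [DG], makes no difference.

2. Let $\psi_\nu(Q)=Q^{-\tau}$. Let $\sigma_N$ be the largest $\sigma\le l$ with $\tau\sigma+\iota\max(0,\sigma-l+1)\le N$, where $\iota=1$ if $\infty\in S$ and $\iota=0$ otherwise. Then
$$m-l+\sigma_{n+1}\le\dim\mathcal W\le m-l+\sigma_M .$$
The left inequality is an equality if $n\le3$, or $l=1$, or $\sigma_{n+1}\ge l-\frac12$. In Theorem 1.4(b) the right one is an equality.

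3. For $l\ge2$, Theorem 1.4(a) shows that $\frac12$ in (i) cannot be replaced by a number greater than $1$. We do not determine the best constant.

4. Condition (I4) cannot simply be dropped. Take $S=\{p\}$ and $\Theta_p=\beta-f_p^{(1)}$, with $\beta\in\mathbb Z_p$ sufficiently well approximable by integers. The vectors $(a_0,1,0,\dots,0)$ then give $\mathcal W=\mathbf U$.

5. The division according to the size of the derivative follows [BKM], and subtracting two solutions goes back to Sprindžuk. Section 3 adapts the constructions of [BBKM, BaBeVe, DG] to rectangles, in the spirit of [KW]. Lemma 2.3 is a variant of the mass transference principles of [BV, KR, He]. The main new tool is Proposition 4.4, which replaces quantitative nondivergence. It uses generalised Wronskians, familiar from Roth's lemma.

## 2. General setup

We write $q=\log Q$. For a positive number $Q$, we put $Q_\infty=Q$ and $Q_p=1$. Hausdorff content $\mathcal H^s_\infty$ is defined using the radii $\operatorname{rad}(B)$ of covering balls.

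### 2.1. Localisation

It suffices to work in a small closed ball $X=\prod X_\nu$ about an arbitrary point of $\mathbf U$. We assume that all our maps are given by power series on $3X$. Fix a norm on the finite-dimensional span of $1,f_\nu^{(1)},\dots,f_\nu^{(n)},\Theta_\nu$. For some $k_0\ge n$, the $k_0$-jet at the centre is injective on each of these spaces. If $X$ is small, this holds uniformly on $3X$.

For $G$ in such a space and $t\ge0$, put
$$\|G\|_{x,t}=\max_{|\alpha|\le k_0}|\partial^\alpha G(x)|_\nu\,e^{-|\alpha|t}.$$
Then $\|G\|_{x,0}\asymp\|G\|$ and $\|G\|_{x,t}\gg e^{-k_0t}\|G\|$. Let $\widetilde G$ be the Taylor polynomial of degree $k_0$ at $x$. Taylor's theorem gives
$$\|G\|_{y,t}\asymp\|G\|_{x,t},\qquad\|G-\widetilde G\|_{y,t}\ll e^{-t}\|G\|_{x,t}\qquad(\|x-y\|\le e^{-t}).\tag{2.1}$$

A *generalised Wronskian* of $G_1,\dots,G_k$ is a determinant $\det(\partial^{\alpha_i}G_j)$ with $|\alpha_i|\le i-1$. In characteristic zero, linearly independent power series have a nonzero generalised Wronskian [BD]. We call $X$ *generic* if, for each $\nu$, some generalised Wronskian of $1,f_\nu^{(1)},\dots,f_\nu^{(n)}$ has no zero on $X_\nu$.

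### 2.2. Two estimates

Call $\mathbf a$ *admissible* if $H(\mathbf a)\le Q$ and $\prod_\nu(\|F_{\mathbf a,\nu}\|/Q_\nu)\ge c_0/Q$, where $c_0>0$ is a small constant. By the product formula, the following vectors are admissible for large $Q$:

* if $\Theta=0$, all nonzero $\mathbf a$ with $H(\mathbf a)\le Q$;
* under (I4), all $\mathbf a$ with $Q/2<H(\mathbf a)\le Q$ and $(a_1,\dots,a_n)\ne0$.

In the second case we use $\|F_{\mathbf a,\infty}\|\asymp Q$ and $\|F_{\mathbf a,p}\|\gg\max_{i\ge1}|a_i|_p$.

Put $\delta=1/(3l)$, and consider the system
$$H(\mathbf a)\le Q,\qquad|F_{\mathbf a,\nu}(x_\nu)|_\nu\le Q_\nu\rho_\nu\quad(\nu\in S).\tag{2.2}$$
Let $W^{\rm large}(Q,\rho)$ be the set of $\mathbf x\in X$ having a solution such that $\|\nabla F_{\mathbf a,\nu}(x_\nu)\|\ge\frac12Q_\nu Q^{-\delta}$ at every $\nu$ with $\rho_\nu<Q^{-3\delta}$. Let $W^{\rm small}(Q,\rho)$ be the set of $\mathbf x\in X$ having an admissible solution such that $\|\nabla F_{\mathbf a,\nu}(x_\nu)\|<Q_\nu Q^{-\delta}$ at some $\nu$ with $\rho_\nu<Q^{-3\delta}$.

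**Proposition 2.1.** *For every ball $B\subset X$ and $Q\ge Q_0(B)$,*
$$|W^{\rm large}(Q,\rho)\cap B|\ll Q^{n+1}|B|\prod\rho_\nu ,$$
*with a constant independent of $B$ and $\rho$.*

**Proposition 2.2.** *Assume (i), or (ii), or (iii) with $X$ generic. There is $c>0$ such that*
$$\mathcal H^s_\infty(W^{\rm small}(Q,\rho))\ll Q^{-c}$$
*whenever $\rho\in(0,1]^S$ and $\Phi_\sigma(\rho)\le Q^{-n-1}$.*

These are proved in Sections 4–6, independently of Section 3.

### 2.3. A transference lemma

**Lemma 2.3.** *Let $0<s<m$, and let $O_1,O_2,\dots$ be open subsets of $X$. Suppose that every open ball $B\subset X$ carries a measure $\lambda$ with these properties:*

* *$\lambda(B)\ge c\operatorname{rad}(B)^s$, with $c>0$ independent of $B$;*
* *$\lambda(B(y,h))\le h^s$ for all $y$ and $h$;*
* *for every $k$ and $\lambda$-almost every $y$,*
$$\limsup_{h\to0}\frac{\mathcal H^s_\infty(O_k\cap B(y,h))}{\lambda(B(y,15h))}>0.$$

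*Then $\mathcal H^s(\bigcap O_k)=\infty$.*

*Proof.* Given balls $D_i$ with $\sum\operatorname{rad}(D_i)^s<\infty$, let $w(E)$ be the sum of $\operatorname{rad}(D_i)^s$ over the $D_i$ meeting $E$. Let $\mu$ be an outer measure, and let $\zeta(y,h)\ge\mu(B(y,15h))$. We claim that
$$w(B(y,h))=o(\zeta(y,h))\quad\text{for $\mu$-almost every }y\notin\textstyle\bigcup2D_i.\tag{2.3}$$
Consider the points $y\notin\bigcup2D_i$ where the upper limit of the ratio exceeds $\gamma>0$. Around each, choose a ball $B_y$ that has ratio greater than $\gamma$ and misses $D_1,\dots,D_N$. Every $D_i$ meeting $B_y$ lies in $3B_y$. The Vitali covering lemma, applied to the balls $3B_y$, bounds the $\mu$-measure of these points by $\gamma^{-1}\sum_{i>N}\operatorname{rad}(D_i)^s$. Letting $N\to\infty$ proves (2.3).

First let the $D_i$ cover $O_k\cap B$. By (2.3) with $\mu=\lambda$, the balls $2D_i$ cover $\lambda$-almost all of $B$. Hence
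$$\mathcal H^s_\infty(O_k\cap B)\ge2^{-s}c\operatorname{rad}(B)^s.$$

Now let the $D_i$ cover $\bigcap O_k$, and fix $0<c'<4^{-s}c$. Suppose that a closed ball $B$ satisfies $w(B)\le c'\operatorname{rad}(B)^s$. Apply (2.3) to the $D_i$ meeting $B$, with $\mu=\mathcal H^s_\infty$ and $\zeta=(15h)^s$. By the last display, $O_k\cap B$ contains arbitrarily small closed balls satisfying the same inequality as $B$. Doing this for $k=1,2,\dots$ gives a point of $\bigcap O_k$ that lies in no $D_i$, a contradiction.

Thus $w(B)>c'\operatorname{rad}(B)^s$ for every closed ball. Taking $\asymp h^{-m}$ separated balls of radius $h$, and covers of small mesh, we get $\mathcal H^s(\bigcap O_k)\gg h^{s-m}$. Let $h\to0$. ∎

## 3. Proof of the divergence theorem

By (I2), after discarding a Haar null set, we may assume that for each $\nu$ some $\partial_if_\nu^{(j)}$ is bounded away from $0$ on $X_\nu$. For $(a_1,\dots,a_n)\ne0$, call $\mathbf z$ a *simple zero* of $\mathbf a$ if
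$$F_{\mathbf a,\nu}(z_\nu)=0,\qquad\|\nabla F_{\mathbf a,\nu}(z_\nu)\|\gg H(\mathbf a)_\nu\qquad(\nu\in S),$$
with a constant depending only on $X$. In a ball of fixed radius about $z_\nu$, the zero set is then a uniformly Lipschitz graph.

**Lemma 3.1.** *Let $B\subset X$ be a ball and $\prod\rho_\nu=Q^{-n-1}$, with $\max\rho_\nu$ small in terms of $B$. For all $\mathbf x$ in a subset of $\frac12B$ of measure $\gg|B|$, there is $\mathbf a$ with $H(\mathbf a)\asymp Q$ and a simple zero $\mathbf z$ such that $\|x_\nu-z_\nu\|\ll\rho_\nu$ for all $\nu$. The constants do not depend on $B$.*

*Proof.* Let $\Gamma$ be the lattice of $\mathbf a\in\mathbb Z^{n+1}$ with $|L_{\mathbf a,p}(x_p)|_p\le\rho_p$ for finite $p\in S$. Let $K$ be the cube $[-Q,Q]^{n+1}$, cut by $|L_{\mathbf b,\infty}(x_\infty)|\le Q\rho_\infty$ if $\infty\in S$. Then $\operatorname{vol}K\asymp\operatorname{covol}\Gamma$.

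Apply Propositions 2.1 and 2.2 with $\Theta=0$, $s=m$ and height $\kappa Q$, where $\kappa$ is a small constant. They show that $\kappa K\cap\Gamma=\{0\}$ on at least half of $\frac12B$. For these $\mathbf x$, Minkowski's second theorem bounds all successive minima by a constant.

For finite $p$, choose a vector in $\mathbb Z_p^{n+1}$ with $F(x_p)=0$ and $\|\nabla F(x_p)\|\gg1$. This can be done with only $a_0$ and $a_j\in\{0,1\}$ nonzero. By the Chinese remainder theorem, some $\mathbf a^0\in\mathbb Z^{n+1}$ satisfies $|F(x_p)|_p\le\rho_p$ and $\|\nabla F(x_p)\|\gg1$ at all these primes. So does every element of $\mathbf a^0+N\Gamma$, for a suitable fixed integer $N$.

This coset meets every translate of $CK$, for a constant $C$. Centre the translate at $(b_0,0,\dots,C'Q,\dots,0)$, with $C'$ large. If $\infty\in S$, put $C'Q$ in the position $j$ belonging to the real place, and choose $b_0$ so that $F(x_\infty)=0$. Otherwise take $b_0=0$.

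We obtain $\mathbf a$ with $H(\mathbf a)\asymp Q$, $|F_{\mathbf a,\nu}(x_\nu)|\ll Q_\nu\rho_\nu$ and $\|\nabla F_{\mathbf a,\nu}(x_\nu)\|\gg Q_\nu$. Newton's method gives $\mathbf z$. ∎

**Proposition 3.2.** *Let $r_\nu$ be any positive non-increasing functions tending to $0$ with $\sum Q^n\prod r_\nu(Q)=\infty$. For almost every $\mathbf x\in X$, infinitely many $\mathbf a$ have a simple zero $\mathbf z$ with $\|x_\nu-z_\nu\|<r_\nu(H(\mathbf a))$ for all $\nu$.*

*Proof.* Put $r_{\nu,j}=r_\nu(C2^j)$, with $C$ large, and $\epsilon_j=2^{(n+1)j}\prod r_{\nu,j}$. Then $\sum\epsilon_j=\infty$. We first find a place $\omega$ and a subsequence on which
$$\epsilon_j\le1,\quad\sum\epsilon_j=\infty,\quad r_{\omega,j}\text{ decreases geometrically},\quad r_{\omega,j}/\epsilon_j\to0.$$

If $\epsilon_j\ge1$ infinitely often, decrease one $r_{\omega,j}$ to make $\epsilon_j=1$, and take a sparse subsequence. Otherwise, keep the $j$ with $\prod r_{\nu,j+1}\le\frac12\prod r_{\nu,j}$. At every other $j$ we have $\epsilon_{j+1}\ge2\epsilon_j$, so the sum still diverges. By pigeonholing, we may assume that $r_{\omega,j+1}\le2^{-1/l}r_{\omega,j}$ for a fixed $\omega$. Finally, delete the $i$th remaining index if its $\epsilon_j$ is less than $i^{-2}$.

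Fix a ball $B$. Apply Lemma 3.1 with $Q=2^j$, $\rho_{\omega,j}=r_{\omega,j}/\epsilon_j$, and $\rho_{\nu,j}=r_{\nu,j}$ for $\nu\ne\omega$. A covering argument gives disjoint boxes in $B$ of radii $\asymp\rho_{\nu,j}$, centred at simple zeros, of total measure $\asymp|B|$. In each box take the product of the $r_{\nu,j}$-neighbourhoods of the corresponding zero sets. It occupies a proportion $\asymp\epsilon_j$ of the box. The union $E_j$ of these products therefore has measure $\asymp\epsilon_j|B|$.

Let $i<j$. For $\nu\ne\omega$ we have $\rho_{\nu,j}\le r_{\nu,i}$. So the boxes of level $j$ that meet $E_i$ have total measure $\ll\epsilon_i(1+\rho_{\omega,j}/r_{\omega,i})|B|$. Hence
$$|E_i\cap E_j|\ll(\epsilon_i\epsilon_j+\epsilon_i\,r_{\omega,j}/r_{\omega,i})|B|.$$
The divergence Borel–Cantelli lemma gives $|\limsup E_j|\gg|B|$. The constant is independent of $B$, so the density theorem completes the proof. ∎

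*Proof of Theorem 1.1.* Multiply the $r_\nu$ by a small constant, so that (1.1) holds whenever each $x_\nu$ is within $2r_\nu(H(\mathbf a))$ of a zero of $F_{\mathbf a,\nu}$. For $s=m$, apply Proposition 3.2.

Let $s<m$. At each $Q$, arrange the radii as $r_1\ge\dots\ge r_l$ and put
$$\xi=\min_{0\le j\le\sigma}\Big(\frac{\Phi_\sigma(r)}{r_1\cdots r_j}\Big)^{1/(l-j)}.$$
This is non-increasing in $Q$, tends to $0$, and is at least $r_{\lfloor\sigma\rfloor+1}$. Consequently
$$\prod\max(r_\nu,\xi)=\max_j\,r_1\cdots r_j\,\xi^{l-j}=\Phi_\sigma(r).$$

Proposition 3.2 applies to the functions $\max(r_\nu,\xi)$. Take $\mathbf x,\mathbf a,\mathbf z$ as in its conclusion, and evaluate all functions at $H(\mathbf a)$. If $r_\nu\ge\xi$, let $E_\nu=B(x_\nu,\xi)$. Otherwise, let $E_\nu$ be the $r_\nu$-neighbourhood of the zeros of $F_{\mathbf a,\nu}$ in $B(z_\nu,\xi)$.

The set $E=\prod E_\nu$ lies in $B(\mathbf x,3\xi)$, and (1.1) holds on it. By (1.2), any ball $D$ of radius $h$ satisfies
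$$\frac{|E\cap D|}{|E|}\ll\frac{h^{m-l}\prod\min(r_\nu,h)}{\xi^{m-l}\prod\min(r_\nu,\xi)}=\frac{h^m\,\Phi_\sigma(r)}{\xi^m\prod\max(r_\nu,h)}\le\frac{h^s}{\xi^m}.$$
Hence $\mathcal H^s_\infty(E)\gg\xi^m$. Let $O_k$ be the set where (1.1) has a solution with $H(\mathbf a)\ge k$ and $(a_1,\dots,a_n)\neq0$. Lemma 2.3 applies, with $\lambda$ a multiple of Haar measure on $B$. ∎

## 4. Counting solutions across scales

Put $\chi(k)=k(k+1)/2$, and note that $\chi(k)\ge2k-1$. The idea of this section is as follows. Consider, in a small box, the points where some solution vanishes approximately to order $k$. Either they lie near a hypersurface, or passing to a box $\theta$ times as large multiplies the number of solutions by about $\theta^{\chi(k)}$. This can fail when the span of the solutions drops, but that happens at most $n+1$ times.

### 4.1. Some auxiliary lemmas

Polynomials below have $m_\nu$ variables and coefficients in $\mathbb Q_\nu$, and $\eta>0$ is sufficiently small.

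**Lemma 4.1.** *Let $W\ne0$ have degree at most $N$. The points of the unit ball where $|W|\le\eta^{N+1}\|W\|$ can be covered by $O(\eta^{1-m_\nu})$ balls of radius $\eta$.*

*Proof.* At such a point $y$, some derivative of positive order is $\gg\|W\|$. Thus $\sup|W|\ll\eta\sup\|\nabla W\|$ on $B(y,\eta)$. Since the degree is bounded, $|W|\le C\eta\|\nabla W\|$ on a fixed proportion of this ball.

On each line in direction $i$ on which $W\not\equiv0$, the inequality $|W|\le C\eta|\partial_iW|$ places the point within $O(\eta)$ of a root. So the set where $|W|\le C\eta\|\nabla W\|$ has measure $O(\eta)$ in a bounded region. Now take a maximal $\eta$-separated set of points $y$. ∎

**Lemma 4.2.** *There is $C_1>k_0+1$ with the following property. Let $1\le k\le k_0$ and $\theta\le\eta^{C_1}$. Consider a family of pairs $(y,G)$, with $y$ in the unit ball and $G$ a polynomial of degree at most $k_0$, such that*
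$$\|G\|\asymp1,\qquad|\partial^\alpha G(y)|\ll\theta\quad(|\alpha|<k).$$
*Then there is a union $Z$ of $O(\eta^{1-m_\nu})$ balls of radius $\eta$ such that, at each point $y\notin Z$ of the family, some generalised Wronskian of $k$ differences of the polynomials has absolute value at least $\eta^{C_1-1}$.*

*Proof.* By compactness of the Grassmannian, the largest norm of a generalised Wronskian of $G_1,\dots,G_j$ is $\asymp\|G_1\wedge\dots\wedge G_j\|$.

Start with any $G_1$. Suppose that $G_1,\dots,G_j$ have been chosen, with $j\le k$, and let $W=\det(\partial^{\alpha_i}G_{i'})$ be their largest Wronskian. If $|W(y)|\le\eta^{k_0^2+1}\|W\|$ for every pair, Lemma 4.1 finishes the proof. Otherwise take a pair $(y,G_{j+1})$ for which this fails.

Since $|\alpha_i|<k$, the numbers $\partial^{\alpha_i}G_{j+1}(y)$ are $O(\theta)$. We can make them vanish by subtracting from $G_{j+1}$ a combination of $G_1,\dots,G_j$ with coefficients $O(\theta/|W(y)|)$. If $C_1$ is large, the result still has norm $\asymp1$. Hence
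$$\|G_1\wedge\dots\wedge G_{j+1}\|\gg|W(y)|\gg\eta^{k_0^2+1}\|G_1\wedge\dots\wedge G_j\|.$$

If we reach $G_{k+1}$, the wedge product of the $k$ differences $G_i-G_1$ is bounded below by a power of $\eta$ that depends only on $k_0$. Apply Lemma 4.1 to their largest Wronskian. ∎

A *body* $\mathcal B$ consists of a symmetric convex body $\mathcal B_\infty\subset\mathbb R^{n+1}$ and open submodules $\mathcal B_p\subset\mathbb Z_p^{n+1}$ for finite $p\in S$. Let $N(\mathcal B)$ count the integer vectors lying in every component.

For a rational subspace $V$, let $V_\nu$ be its completion and $H(V)$ the covolume of $V\cap\mathbb Z^{n+1}$. Give $V_p\cap\mathbb Z_p^{n+1}$ volume $1$. If the integer points of $\mathcal B$ span $V$, the classical bounds of van der Corput and Blichfeldt give
$$N(\mathcal B)\asymp H(V)^{-1}\prod_{\nu\in S\cup\{\infty\}}\operatorname{vol}(\mathcal B_\nu\cap V_\nu).\tag{4.1}$$

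**Lemma 4.3.** *Let $\mathcal B'\subset\mathcal B$ differ only at $\nu$, and suppose that their integer points span the same space $V$. Let $\mathbf b_1,\dots,\mathbf b_k\in\mathcal B_\nu\cap V_\nu$, and let $\ell_1,\dots,\ell_k$ be linear forms with $|\ell_i|\le\gamma_i$ on $\mathcal B'_\nu$. Then*
$$|\det(\ell_i(\mathbf b_j))|_\nu\,N(\mathcal B')\ll\gamma_1\cdots\gamma_k\,N(\mathcal B).$$

*Proof.* We may assume that the determinant is nonzero. Up to a normalisation independent of the body, the volume of a symmetric convex body or module in $V_\nu$ is comparable to the volume of its image under $\ell=(\ell_i)$ times the volume of its section by $\ker\ell$.

The two sections are nested. The image of $\mathcal B_\nu\cap V_\nu$ has volume $\gg|\det(\ell_i(\mathbf b_j))|$, and that of $\mathcal B'_\nu\cap V_\nu$ has volume $\ll\prod\gamma_i$. Apply (4.1). ∎

### 4.2. Profiles and itineraries

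A *profile* is a family of functions
$$u_\nu(t)=\min_{0\le k\le k_0}(b_{k,\nu}+kt).$$
The right derivative $k_\nu(t)$, called the *slope*, is integer-valued and non-increasing.

Fix a constant $A$, and let $1\le P\ll Q$. A set $Y\subset X$ *has profile $u$ at height $P$* if each $\mathbf x\in Y$ has a nonempty set $\mathcal A_{\mathbf x}$ of integer vectors of height at most $P$ such that
$$\max_{\mathbf a\in\mathcal A_{\mathbf x}}\|F_{\mathbf a,\nu}\|_{x_\nu,t}\asymp P_\nu e^{-u_\nu(t)}\qquad(\nu\in S,\ 0\le t\le2Aq),\tag{4.2}$$
with uniform constants.

For $\mathbf t=(t_\nu)$, let $\mathcal B(\mathbf x,\mathbf t)$ be the body defined by
$$H(\mathbf b)\le2P,\qquad\|L_{\mathbf b,\nu}\|_{x_\nu,t}\le C_2P_\nu e^{-u_\nu(t)}\quad(\nu\in S,\ 0\le t\le t_\nu).$$
It shrinks as $\mathbf t$ grows. Let $N(\mathbf x,\mathbf t)\ge1$ be its number of integer points. By (2.1), we can fix $C_2$ so that
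$$\mathcal A_{\mathbf x'}-\mathcal A_{\mathbf x''}\subset\mathcal B(\mathbf x,\mathbf t)\quad\text{if }\|x'_\nu-x_\nu\|,\|x''_\nu-x_\nu\|\le e^{-t_\nu}\text{ for all }\nu.\tag{4.3}$$

A *schedule* assigns to each $\mathbf t$ either the instruction to stop or a place $\nu$ with $t_\nu\le Aq$. An *itinerary* starts at $\mathbf t=0$ and repeatedly increases the scheduled coordinate, until it is told to stop. Each step is either *long*, of length $\Delta$, or *short*, of length $\Delta'$. Let $D(\mathbf t)$ be the total length of the short steps before $\mathbf t$.

Below, $\varepsilon>0$ is small and $Q$ is large in terms of $\varepsilon$. Constants in $O(\varepsilon)$ do not depend on $\varepsilon$. We write $a\preceq b$ for $a\le b+O(\varepsilon q)$.

**Proposition 4.4.** *There are constants $\Delta>\Delta'\ge1/\varepsilon$ with the following property. Given a schedule, a set $Y$ with profile $u$ can be split into $Q^{O(\varepsilon)}$ pieces, each with an itinerary, such that:*

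*(a) for every $\mathbf t$ in the itinerary, the piece is covered by $Q^{O(\varepsilon)}\exp(\sum m_\nu t_\nu-D(\mathbf t))$ boxes with radii $e^{-t_\nu}$;*

*(b) for each $\mathbf x$ in the piece, all but $O(1)$ long steps $\mathbf t\to\mathbf t'$ satisfy*
$$N(\mathbf x,\mathbf t')\le e^{-(\chi(k)-\varepsilon)\Delta}N(\mathbf x,\mathbf t),$$
*where $k=k_\nu(t_\nu)$ is the slope at the place being advanced.*

*Proof.* Take $\Delta'$ large and $\Delta=(C_1+1)\Delta'/\varepsilon$. Put $\eta=e^{-\Delta'}$ and $\theta=e^{-\Delta}$. Starting from $Y$, we repeatedly subdivide into cells. A cell at time $\mathbf t$ has diameter at most $e^{-t_\nu}$ in each coordinate $\nu$.

Consider a cell. Let $\nu$ be the scheduled place, $t=t_\nu$ and $k=k_\nu(t)$. Suppose first that $k=0$, or $t<\Delta$, or the slope changes in $[t,t+\Delta]$. Then the whole cell takes a long step and is cut into $O(\theta^{-m_\nu})$ cells. For $k=0$, the inequality in (b) is trivial. The other two cases occur $O(1)$ times along an itinerary.

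Otherwise, fix the $\nu$-coordinate $z$ of a point of the cell. Choose $\varpi,\kappa\in\mathbb Q_\nu$ with $e^{-t}\le|\varpi|\ll e^{-t}$ and $|\kappa|\asymp e^{u_\nu(t)}/P_\nu$. For each $\mathbf x$ in the cell, take $\mathbf a\in\mathcal A_{\mathbf x}$ attaining the maximum in (4.2) at $(\nu,t)$. Let $G$ be the Taylor polynomial of degree $k_0$ at $0$ of $y\mapsto\kappa F_{\mathbf a,\nu}(z+\varpi y)$, and pair it with $y=(x_\nu-z)/\varpi$.

By (2.1), $\|G\|\asymp1$, and passing to $G$ changes derivatives by $O(e^{-t})=O(\theta)$. By (4.2) at $t+\Delta$, we have $|\partial^\alpha G(y)|\ll\theta$ for $|\alpha|<k$. So Lemma 4.2 applies. The points with $y\in Z$ take a short step and are cut into $O(\eta^{1-m_\nu})$ cells. The others take a long step and are cut into $O(\theta^{-m_\nu})$ cells.

Let $\mathbf x$ be of the second kind. By (4.3), the differences in Lemma 4.2 come from integer points $\mathbf b_1,\dots,\mathbf b_k$ of $\mathcal B(\mathbf x,\mathbf t)$. The forms
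$$\ell_i(\mathbf b)=\kappa\varpi^{|\alpha_i|}\partial^{\alpha_i}L_{\mathbf b,\nu}(x_\nu)$$
satisfy $|\det(\ell_i(\mathbf b_j))|\ge\eta^{C_1}$. On $\mathcal B(\mathbf x,\mathbf t')_\nu$ they satisfy $|\ell_i|\ll\theta^{k-|\alpha_i|}\le\theta^{k-i+1}$. Unless the span of the integer points drops, Lemma 4.3 gives
$$N(\mathbf x,\mathbf t')\ll\eta^{-C_1}\theta^{\chi(k)}N(\mathbf x,\mathbf t).$$
For fixed $\mathbf x$, the span drops at most $n+1$ times. This proves (b).

A piece is the union of the final cells with a given sequence of step types. There are $O(\varepsilon q)$ steps. So both the number of sequences and the product of the implied constants are $Q^{O(\varepsilon)}$. This proves (a). ∎

## 5. Proof of Theorem 1.2

### 5.1. The small derivative

We begin with a reduction that is also used in Section 6. Put $A=M/(\sigma-\bar\sigma+1)$. Replacing $\rho_\nu$ by $\max(\rho_\nu,Q^{-A})$ enlarges the sets under study. It preserves any upper bound for $\Phi_\sigma(\rho)$ that is at least $Q^{-M}$. So we may assume that $R_\nu=-\log\rho_\nu\le Aq$.

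For an admissible $\mathbf a$ and a point $\mathbf x$, let $b_{k,\nu}$ be
$$\Big\lceil-\log\max_{|\alpha|=k}\big(|\partial^\alpha F_{\mathbf a,\nu}(x_\nu)|/Q_\nu\big)\Big\rceil,$$
truncated to the interval $[0,(2Ak_0+2)q]$. This gives $q^{O(1)}$ profiles. Each satisfies (4.2) with $P=Q$ and $\mathcal A_{\mathbf x}=\{\mathbf a\}$. It therefore suffices to treat the set $Y$ of all points at which some admissible vector produces one given profile.

For a solution of (2.2) we have $b_{0,\nu}\ge R_\nu$. Let $T_\nu\ge0$ be the first time at which $u_\nu\ge R_\nu$. The slope is at least $1$ before $T_\nu$, so $T_\nu\le R_\nu$.

Put $u_0=\sum u_\nu(0)$. Admissibility gives $u_0\le q+O(1)$, and hence $N(\mathbf x,0)\ll e^{(n+1)(q-u_0)}$. By Proposition 4.4(b), the itinerary of every nonempty piece satisfies
$$\sum_\nu\int_{\text{long steps at }\nu}\chi(k_\nu(t))\,dt\preceq(n+1)(q-u_0).\tag{5.1}$$

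Suppose that the derivative is small at the place $\omega$. Then $R_\omega$, $b_{0,\omega}$ and $b_{1,\omega}$ are all at least $\delta q$. Let $t_*$ be the first time at which $u_\omega\ge\delta q$. Then
$$k_\omega\ge2\text{ on }[0,t_*),\qquad t_*\le\min(T_\omega,\delta q),\qquad u_0+t_*\ge\delta q/k_0.\tag{5.2}$$

*Proof of Proposition 2.2 in cases (i) and (ii).* Put $d=m-s$ and $T=\max T_\nu$. Use the schedule that advances a smallest coordinate until all coordinates have reached $T$. The coordinates then stay within $\Delta$ of each other.

Fix a piece. Let $D(t)$ be the length of the short steps inside $[0,t]$, summed over the places. Fix a small $\gamma>0$, and take $\varepsilon$ much smaller. If $D(t)\ge d\,t+\gamma q$ for some $t\le T$, then Proposition 4.4(a) bounds the content of the piece by $Q^{-\gamma+O(\varepsilon)}$, as required.

Suppose instead that $D(t)<d\,t+\gamma q$ throughout. Replace $k_\nu(t)$ by $0$ for $t\ge T_\nu$, and put $K=\max_\nu k_\nu$. Since $\chi(K)$ is non-increasing, integration by parts gives
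$$\sum_\nu\int_{\text{short steps at }\nu}\chi(k_\nu)\le\int_0^T\chi(K)D'\le d\int_0^T\chi(K)+O(\gamma q).$$
Adding (5.1), we obtain
$$(n+1)u_0+\int_0^T\Big(\sum_\nu\chi(k_\nu)-d\,\chi(K)\Big)\le(n+1)q+O(\gamma q).\tag{5.3}$$

In case (i), $d<\frac12$. For $K\ge1$,
$$(1-d)\chi(K)\ge(1-d)(2K-1)=K-d+(1-2d)(K-1).$$
So the left side of (5.3) is at least
$$\sum R_\nu-d\max R_\nu+nu_0+(1-2d)t_*.$$
Here $\sum R_\nu-d\max R_\nu=-\log\Phi_\sigma(\rho)\ge(n+1)q$.

In case (ii), the integrand is $\sigma\chi(k_\omega)$. The left side is then at least $\sigma R_\omega+nu_0+\sigma t_*$, and $\sigma R_\omega\ge(n+1)q$.

In both cases, (5.2) contradicts (5.3) when $\gamma$ is small. ∎

### 5.2. The large derivative

*Proof of Proposition 2.1.* Put $\eta_\nu=\max(\rho_\nu,Q^{-3\delta})$. Fix $\mathbf a$ and a place with $\rho_\nu<\eta_\nu$, and write $G=F_{\mathbf a,\nu}/Q_\nu$. The second derivatives of $G$ are bounded.

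Cover the points of $B_\nu$ where $\|\nabla G\|\ge\frac12Q^{-\delta}$ by boundedly overlapping balls of radius $cQ^{-\delta}$, with $c$ small. On the double of each ball, one partial derivative has essentially constant size $\gamma\gg Q^{-\delta}$. Consider a line in that direction. On it, the set $\{|G|\le\rho_\nu\}$ has measure $\ll\rho_\nu/\gamma$. If that set meets the ball, then $\{|G|\le2\eta_\nu\}$ has measure $\gg\eta_\nu/\gamma$ in the doubled ball.

By Fubini's theorem,
$$|W^{\rm large}(Q,\rho)\cap B|\ll\prod\frac{\rho_\nu}{\eta_\nu}\int_{2B}\#\{\mathbf a:H(\mathbf a)\le Q,\ |F_{\mathbf a,\nu}(x_\nu)|\le2Q_\nu\eta_\nu\ \forall\nu\}\,d\mathbf x.$$
For fixed $a_1,\dots,a_n$, the coefficient $a_0$ lies in one interval and one residue class. This leaves $\ll1+Q\prod\eta_\nu$ choices. Since $\prod\eta_\nu\ge Q^{-1}$, the integrand is $\ll Q^{n+1}\prod\eta_\nu$. ∎

*Proof of Theorem 1.2.* In case (iii), assume for now that $X$ is generic. That case of Proposition 2.2 is proved in §6.2, and the assumption is removed in §6.3.

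Let $Q$ run over the powers of $2$, and put $\rho=r(Q/2)$. By monotonicity, $\sum_QQ^{n+1}\Phi_\sigma(\rho)<\infty$. Every point of $\mathcal W\cap X$ has an admissible solution of (2.2) for infinitely many $Q$.

For a given $Q$, consider the points that have such a solution and lie outside $W^{\rm small}(Q,\rho)$. With $h=\rho_{\bar\sigma}$, their $h$-neighbourhood in $X$ lies in $W^{\rm large}(Q,(C\max(\rho_\nu,h))_\nu)$. By Proposition 2.1 and (1.2), their content is
$$\ll h^{s-m}Q^{n+1}\prod\max(\rho_\nu,h)=Q^{n+1}\Phi_\sigma(\rho).$$
By Proposition 2.2, $W^{\rm small}(Q,\rho)$ has content $\ll Q^{-c}$. Both bounds are summable, so $\mathcal H^s(\mathcal W\cap X)=0$. ∎

## 6. Proof of Theorem 1.3 and the case $n\le2$

In §6.1 and §6.2, $X$ is generic.

### 6.1. A moment estimate

Let $N_\rho(\mathbf x)$ be the number of solutions of (2.2) with $\Theta=0$, including $\mathbf a=0$.

**Proposition 6.1.** *Let $\rho_\nu\ll1$ and $\prod\rho_\nu\ll Q^{-M}$. Then $\int_XN_\rho\le Q^{O(\varepsilon)}$. If $n\le2$, then also $\int_XN_\rho^{6/5}\le Q^{O(\varepsilon)}$.*

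*Proof.* Take $\Theta=0$. Scaling $\rho$ by constants changes $N_\rho$ by a bounded factor. So we may assume that $R_\nu=-\log\rho_\nu\ge0$ and $\sum R_\nu=Mq$.

Since $X$ is generic, any subspace of $\mathbb Q_\nu^{n+1}$ of dimension at least $n+1-k$, where $0\le k\le n$, contains a unit vector $\mathbf b$ with
$$\max_{|\alpha|\le k}|\partial^\alpha L_{\mathbf b,\nu}(x_\nu)|\gg1.\tag{6.1}$$
Indeed, choose $\mathbf b$ annihilated by the last $n-k$ rows of the Wronskian matrix.

*Step 1: the profile of a subspace.* Let $V$ be rational, of dimension $i\in[1,n]$, and put $j=n+1-i$. Choose integers $h,\mu\ge0$ such that $H(V)\asymp e^h$ and the last successive minimum of $V\cap\mathbb Z^{n+1}$ is $\asymp e^\mu$. Then $\mu\le h+O(1)$. We consider only subspaces with $\mu\le q+O(1)$.

Let $\mathcal A$ be the set of integer points of $V$ of height at most $P=Ce^\mu$, with $C$ large. It has $\asymp e^{i\mu-h}$ elements and contains a lattice basis. Its convex hull contains a ball of radius $\gg P$ in $V_\infty$. Therefore
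$$\max_{\mathbf a\in\mathcal A}\|L_{\mathbf a,\nu}\|_{x_\nu,t}\asymp P_\nu\max_{\mathbf b\in V_\nu,\ \|\mathbf b\|\le1}\|L_{\mathbf b,\nu}\|_{x_\nu,t}.$$
By (6.1), derivatives of order greater than $j$ can be ignored on the right. After rounding and truncating, we obtain a profile at height $P$ with $u_\nu(0)=0$ and slopes at most $j$. Moreover, $e^{-b_{0,\nu}}$ is comparable to the norm of $\mathbf b\mapsto L_{\mathbf b,\nu}(x_\nu)$ on $V_\nu$, unless both are less than $Q^{-M}$.

A *class* is the set of $\mathbf x$ at which some $V$ produces given data $(i,h,\mu,u)$. There are $q^{O(1)}$ classes. For a class, put
$$R'_\nu=\min(R_\nu,b_{0,\nu}),\qquad g=Mq-\sum R'_\nu\ge0,\qquad\Lambda=iq-h-g.$$
If the vectors counted by $N_\rho(\mathbf x)$ span $V$, then (4.1) gives $N_\rho(\mathbf x)\ll e^\Lambda$. If they span $0$ or $\mathbb Q^{n+1}$, then $N_\rho(\mathbf x)\ll1$. For the first assertion, it thus suffices to bound the measure of a class by $Q^{O(\varepsilon)}e^{-\Lambda}$.

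*Step 2: the measure of a class.* Apply Proposition 4.4, advancing each place until $u_\nu$ reaches $R'_\nu$. Take all steps of slope $j$ first, and call this the first stage. Fix a piece, and let $D$ be the total length of its short steps. The piece has measure at most $Q^{O(\varepsilon)}e^{-D}$, so we must show that $D\succeq\Lambda$.

Fix a point of the piece and its subspace $V$. The count $N(\mathbf x,\mathbf t)$ starts at $O(P^{n+1})$ and never falls below $\#\mathcal A$. So its logarithm decreases by at most $j\mu+h+O(1)$ in total. The slopes are at most $j$ and integrate to $Mq-g$. Hence
$$Mq-g\preceq jD+j\mu+h.\tag{6.2}$$
If $ij<M$, this gives $j(D-\Lambda)\succeq q+(j-1)h-j\mu\succeq0$.

Otherwise $ij=M\ge i+j$, so $i,j\ge2$. We distinguish two cases, according to the span of the integer points of the body at the end of the first stage.

*Suppose that the span is $V$.* The count is then already $\ll\#\mathcal A$, so the later long steps have total length $\preceq0$. The long steps of the first stage have total length $\preceq(j\mu+h)/\chi(j)\preceq h$. All steps together have length at least $(Mq-g)/j$. Therefore
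$$D\succeq iq-g/j-h\ge\Lambda.$$

*Suppose that the span is larger than $V$.* It is then larger throughout the first stage. During that stage, the norm defining $\mathcal B(\mathbf x,\mathbf t)_\nu$ at the place being advanced is comparable to
$$P_\nu^{-1}\max\Big(\|\mathbf b\|,\ \max_{|\alpha|<j}e^{(j-|\alpha|)t_\nu}|\partial^\alpha L_{\mathbf b,\nu}(x_\nu)|\Big).$$
By (6.1) with $k=j-1$, the completed span contains a vector for which one of the derivative terms is comparable to this maximum. Scale it to lie in the body with norm $\asymp1$. Apply Lemma 4.3 to this vector and that one derivative. It shows that all but $O(1)$ short steps of the first stage multiply the count by $O(e^{-\Delta'})$.

Thus (6.2) holds with $(j-1)D$ in place of $jD$, and
$$(j-1)(D-\Lambda)\succeq iq+(j-2)(h+g)-j\mu\succeq0.$$

*Step 3: the case $n\le2$.* Here $M=n+1$. If $i=1$, then $\mu=h+O(1)$, and (6.2) gives $nD\succeq(n+1)\Lambda$. This suffices.

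If $i=n=2$, put $z=q-\mu$. Then (6.2) gives $D\succeq\Lambda+z$. The line through a shortest integer vector of $V$ has height $\asymp e^{h-\mu}$, and its value of $g$ is at most $g+O(1)$. Its value of $\Lambda$ is therefore at least $\Lambda-z-O(1)$. By the case $i=1$, our class has measure at most
$$Q^{O(\varepsilon)}\exp\big(-\max\{\Lambda+z,\tfrac32(\Lambda-z)\}\big)\le Q^{O(\varepsilon)}e^{-6\Lambda/5}.\qquad∎$$

### 6.2. From moments to covers

Assume that $\Phi_\sigma(\rho)\ll Q^{-M}$, and return to a set $Y$ as in §5.1. Write $Y=\bigcup_{\mathbf a}\prod_\nu Y_{\mathbf a,\nu}$, where $\mathbf a$ is admissible and $Y_{\mathbf a,\nu}$ is the set on which $F_{\mathbf a,\nu}$ produces $u_\nu$. Let $v_{\mathbf a,\nu}(t)$ be the measure of the $e^{-t}$-neighbourhood of $Y_{\mathbf a,\nu}$ in $X_\nu$. Then
$$v_{\mathbf a,\nu}(t)\le Q^{O(\varepsilon)}e^{-(t-t')}v_{\mathbf a,\nu}(t')\qquad(0\le t'\le t\le T_\nu).\tag{6.3}$$
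To see this, let $\Delta\le t\le T_\nu-\Delta$. Rescale a ball of radius $e^{-t}$ centred in $Y_{\mathbf a,\nu}$, as in Proposition 4.4. The resulting polynomial has norm $\asymp1$ and is $O(\theta)$ at the points of $Y_{\mathbf a,\nu}$. Lemma 4.1 covers these points by $O(\eta^{1-m_\nu})$ balls of radius $\eta e^{-t}$. Iterating gives (6.3).

Let $T^*$ be the $\bar\sigma$th smallest of the $T_\nu$, and put $\tau_\nu=\min(T_\nu,T^*)$. Assign the weights
$$w_\nu=1,\dots,1,\ \sigma-\bar\sigma+1,\ 0,\dots,0,$$
with sum $\sigma$, in increasing order of $T_\nu$. Put $\varphi=\sum w_\nu T_\nu$. Then $\sum\tau_\nu=\varphi+(m-s)T^*$ and $\varphi\le lT^*$.

Among the $\mathbf t$ with $0\le t_\nu\le\tau_\nu$ and $\sum t_\nu=\varphi$, choose one maximising $\sum u_\nu(t_\nu)$. The vector $(w_\nu T_\nu)$ is a candidate. So, by concavity,
$$\sum u_\nu(t_\nu)\ge\sum w_\nu R_\nu\ge Mq-O(1).\tag{6.4}$$

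Cover $Y$ by balls of radius $e^{-T^*}$. By (6.3), this can be done with the sum of the $s$th powers of the radii
$$\ll e^{(m-s)T^*}\sum_{\mathbf a}\prod_\nu v_{\mathbf a,\nu}(\tau_\nu)\le Q^{O(\varepsilon)}\sum_{\mathbf a}\prod_\nu v_{\mathbf a,\nu}(t_\nu)\le Q^{O(\varepsilon)}\int_{Y'}N_{\rho'}.\tag{6.5}$$
Here $Y'$ is the neighbourhood of $Y$ with radii $e^{-t_\nu}$, and $N_{\rho'}$ is taken at height $2Q$ with $\rho'_\nu=Ce^{-u_\nu(t_\nu)}$. The last inequality follows from (2.1), on subtracting one of the vectors counted at a point from all the others. By (6.4), Proposition 6.1 applies to $\rho'$.

*Proof of Theorem 1.3 on generic balls.* The bound (6.5) is $Q^{O(\varepsilon)}$. By (6.4) and $u_0\le q+O(1)$, we have $T^*\gg q$. So for each $s'>s$, we get $\mathcal H^{s'}_\infty(Y)\ll Q^{-c}$ with $c>0$. Take $\rho=r(Q/2)$, and sum over the profiles and over the powers $Q$ of $2$. This gives $\mathcal H^{s'}(\mathcal W\cap X)=0$. ∎

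*Proof of Proposition 2.2 in case (iii).* Now $M=n+1$ and (5.2) holds. We claim that
$$E:=\sum_\nu(u_\nu(t_\nu)-t_\nu)\gg q.$$
If $\varphi\le q$, this follows from (6.4). Otherwise $t_*\le\min(\tau_\omega,\varphi)$, so some candidate has $t_\omega\ge t_*$. By maximality, $E\ge u_0+t_*\gg q$.

Apply Proposition 4.4, advancing each place to $t_\nu$. By (5.1), (6.4) and $\chi(k)\ge2k-1$, the total length $D$ of the short steps of any piece satisfies
$$\chi(k_0)D\succeq2\sum u_\nu(t_\nu)-\varphi-(n+1)q\succeq E.$$
Hence $|Y'|\ll Q^{-c}$, with $c>0$ independent of $\varepsilon$. By Hölder's inequality and Proposition 6.1, the bound (6.5) is at most $Q^{O(\varepsilon)}|Y'|^{1/6}$. ∎

### 6.3. The non-generic points

We finish Theorems 1.2(iii) and 1.3 by induction on $l$. Let $Z_\nu\subset X_\nu$ be the zero set of a nonzero generalised Wronskian. Points with $x_\nu\notin Z_\nu$ for all $\nu$ lie in generic balls and have been dealt with.

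At each point of $Z_\nu$, some derivative of the Wronskian vanishes and has nonzero gradient. So $Z_\nu$ lies in countably many Lipschitz hypersurfaces. The remaining points of $\mathcal W$ lie in sets $Z_\nu\times\mathcal W'$, where $\mathcal W'$ is the analogue of $\mathcal W$ for $S\setminus\{\nu\}$.

If $\sigma>l-1$, these sets have dimension at most $m-1<s$. Otherwise the hypotheses hold for $S\setminus\{\nu\}$ with the same $\sigma$, because deleting a coordinate does not increase $\Phi_\sigma$. By induction, $\mathcal W'$ is $\mathcal H^{s-m_\nu+1}$-null, or respectively has dimension at most $s-m_\nu+1$. A bounded Lipschitz hypersurface is covered by $O(h^{1-m_\nu})$ balls of any radius $h\le1$, and the assertions follow. ∎

## 7. Proof of Theorem 1.4

Here $m=l$ and $\sigma=s\le l-1$, so $\Phi_\sigma(r)=\psi^s$. In particular, (1.3) converges in (a).

Let $J\subset S$ be a nonempty set of finite places whose complement $J'$ has $l'\ge s$ elements. Let $1\le K\le n-1$. Given a ball $B$, choose $\alpha\in\mathbb Z$ whose diagonal image lies in $\prod_{p\in J}B_p$. A suitable multiple $\lambda$ of Haar measure on $\{\alpha\}\times\prod_{\nu\in J'}B_\nu$ has the first two properties in Lemma 2.3.

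Suppose that $\xi$ is non-increasing, tends to $0$, and satisfies
$$\sum Q^{n-K}\xi(Q)^{l'}=\infty.\tag{7.1}$$
By Proposition 3.2 for $J'$, almost every $\mathbf x'$ has the following property. For infinitely many nonconstant integer polynomials $G$ of degree at most $n-K$, it lies within $\xi$ of a tuple $\mathbf z$ of roots of $G$.

Here and below, $\xi$ and $\psi$ are evaluated at $C_\alpha H(G)$, where $C_\alpha$ is chosen so that this exceeds the height of
$$F(x)=(x-\alpha)^KG(x).$$
The polynomial $F$ satisfies (1.1) on the set
$$\prod_{p\in J}B(\alpha,\psi^{1/K})\times\prod_{p\in J'\setminus\{\infty\}}B(z_p,\psi)\times\{z_\infty\},\tag{7.2}$$
where the balls are open and the last factor is absent if $\infty\notin S$. By Lemma 2.3, we have $\mathcal H^s(\mathcal W)=\infty$ provided that the part of (7.2) within $2\xi$ of $(\alpha,\mathbf x')$ has content $\gg\xi^{l'}$.

Suppose first that $s\le\lfloor l/2\rfloor$. Take $|J|=\lfloor l/2\rfloor$ and $\xi=\psi^{s/(Kl')}\ge\psi^{1/K}$. Projecting to the places in $J$ shows that the content is $\gg\psi^{s/K}=\xi^{l'}$. Therefore
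$$\sum Q^{n-K}\psi(Q)^{s/K}=\infty\quad\Longrightarrow\quad\mathcal H^s(\mathcal W)=\infty.$$
In (a), take $K=2$. The series is $\sum Q^{(n-5)/2}(1+\log Q)^{-1}$, which diverges for $n\ge3$. In (b), take $K=\lfloor(n+1)/2\rfloor$ and $s=M/\tau$. Since $M=K(n+1-K)$, the series is $\sum Q^{-1}$. Thus $\dim\mathcal W\ge M/\tau$, and Theorem 1.3 gives equality.

It remains to prove (a) when $\lfloor l/2\rfloor<s<l-1$. Take $|J|=1$, $K=2$ and $\xi=\psi^\beta$, where
$$\beta=\max\Big\{\frac12,\frac{s-1}{l-2}\Big\}<\frac s{l-1}.$$
The strict inequality ensures (7.1) for large $n$. The relevant part of (7.2) contains a box with one side $\asymp\xi$ and $l-2$ sides $\asymp\psi$. Its content is $\gg\xi\psi^{s-1}\ge\xi^{l-1}$, as required. ∎
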